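# Prescribing the number of normal measures without the Ultrapower Axiom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any model of GCH, any measurable cardinal can be forced to carry exactly one normal measure, or any other possible number of them. A supercompact cardinal can be forced to carry exactly one normal measure of Mitchell order 0 while remaining supercompact. Consequently, relative to $n$ supercompact cardinals alone, the first $n$ measurable cardinals can be strongly compact and carry prescribed numbers of normal measures. Apter, Kaplan and Poveda obtained this conclusion from an additional consequence of the Ultrapower Axiom, which was not known to be consistent with a supercompact cardinal.

## 1. Introduction

Throughout, a *measure* is a normal ultrafilter on a measurable cardinal. It has *order 0* if it concentrates on non-measurable cardinals. The ultrapower by $U$ is $M_U$.

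### Previous results

Kunen [Ku] showed that the measurable cardinal of $L[U]$ has a unique measure. Kunen and Paris [KP] forced the maximal number. Friedman and Magidor [FM] obtained all intermediate values by forcing over $L[U]$. Kaplan's splitting forcing [K1] avoids inner model theory, but it only multiplies the measures already present. Over a general ground model, the smallest number known to be attainable was $\kappa^+$, by Apter, Cummings and Hamkins [ACH].

Goldberg [G, Chapter 2] records two open problems:

- Can one force the least measurable cardinal to carry a unique measure?
- Must a strongly compact cardinal carry more than one measure? This is [G, Question 2.1.2].

Goldberg–Woodin and Gitik–Kaplan obtained models in which the least measurable cardinal is strongly compact and has a unique measure (see [AKP, §1]). They assumed that the Ultrapower Axiom (UA), or a consequence of it, holds together with supercompact cardinals. The strongest result of this kind is the following.

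**Theorem (Apter–Kaplan–Poveda [AKP, Theorem 3.1]).** Assume GCH. Let $\kappa_0<\dots<\kappa_{n-1}$ be supercompact, with no measurable cardinal above $\kappa_{n-1}$, and let $1\le\tau_i\le\kappa_i^{++}$ be cardinals. Assume also:

$(*)$ each $\kappa_i$ carries a unique measure of order 0.

Then in a generic extension GCH holds, the $\kappa_i$ are the first $n$ measurable cardinals, and each $\kappa_i$ is strongly compact with exactly $\tau_i$ measures.

Hypothesis $(*)$ follows from UA. To my knowledge, it was not known to be consistent with even one supercompact cardinal, relative to any large cardinal axiom.

### New results

We remove $(*)$.

**Theorem A.** Assume GCH. Let $\kappa_0<\dots<\kappa_{n-1}$ be supercompact, with at most finitely many measurable cardinals above $\kappa_{n-1}$. Let $1\le\tau_i\le\kappa_i^{++}$ be cardinals. Then there is a set-generic extension, preserving cofinalities and GCH, in which the $\kappa_i$ are the first $n$ measurable cardinals and each $\kappa_i$ is strongly compact with exactly $\tau_i$ measures.

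One can cut the universe at the first inaccessible above $\kappa_{n-1}$, if there is one, and force GCH preserving supercompactness [Me2]. So this configuration is consistent relative to ZFC with $n$ supercompact cardinals.

Theorem A follows from a theorem about a single cardinal, which assumes nothing about the measures of the ground model.

**Theorem B.** Assume GCH. Let $\kappa$ be measurable, let $\mu<\kappa$ be an infinite cardinal, and let $1\le\tau\le\kappa^{++}$ be a cardinal. Each of the following can be forced by a $\mu^{++}$-directed closed poset of size less than $\kappa^{+\omega}$ that preserves cofinalities and GCH and creates no measurable cardinals.

- **(a)** $\kappa$ has exactly $\tau$ measures of order 0. If $\kappa$ was supercompact, it remains supercompact.
- **(b)** $\kappa$ has exactly $\tau$ measures. If $\kappa$ was supercompact, it remains strongly compact. If it was a limit of supercompact cardinals, it remains so.
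- **(c)** $\kappa$ has exactly $\tau$ measures and is the least measurable above $\mu$. If $\kappa$ was supercompact with only finitely many measurables above it, it remains strongly compact.

For $\tau=1$, part (a) shows that a supercompact cardinal can satisfy $(*)$. Part (b) answers the first problem above positively and, relative to a supercompact cardinal, the second negatively.

The uniqueness hypothesis also disappears from Theorems 3.2, 3.3 (supercompact version) and 3.5 of [AKP].

**Corollary C.** Assume GCH, let $\kappa$ be measurable, and let $1\le\tau\le\kappa^{++}$ be a cardinal. One can force $\kappa$ to have exactly $\tau$ measures together with any one of the following.

1. A given supercompact cardinal $\delta<\kappa$ remains supercompact.
2. If $\kappa$ is the least measurable limit of supercompact cardinals, it remains so.
3. If $\kappa$ is supercompact or a limit of supercompact cardinals, it becomes the least measurable cardinal and is strongly compact. There is no restriction on the large cardinals above $\kappa$.

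### Method

Call a measure $U$ on $\kappa$

- *pinned* if some family $\mathcal F\in M_U$ is included in $U$ and in no other measure on $\kappa$;
- *isolated* if some set belongs to $U$ and to no other measure on $\kappa$.

The main step, Proposition 4.3, produces a pinned measure. We build a $\diamondsuit_{\kappa^+}$-like sequence that is generic over the ultrapower and guesses every subset of $\kappa^+$ except the code of $U$. Because it is generic, it can be placed inside the ultrapower by a lift of $U$. Proposition 4.5 then turns a pinned measure into an isolated one, and §5 destroys the unwanted measures.

Meeting dense sets while avoiding one external object is an idea from the Kumabe–Slaman argument [SS] and from [FH]. Nonstationary supports and their fusion come from [FM] and [BU]. Lifting an embedding by fusion at $\kappa$ comes from [FT]. Sections 2 and 3 adapt known techniques, and I include proofs of the versions needed.

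## 2. Iterations

GCH is assumed from now on, and $q\le p$ means that $q$ is stronger. A poset is

- *tame* if it preserves cofinalities and GCH;
- *$\alpha$-directed closed* if directed sets of size $<\alpha$ have lower bounds;
- *$\alpha$-strategically closed* if Player II, moving at even and limit stages, can keep a descending sequence going through all stages below $\alpha$.

For regular $\alpha$, an $\alpha$-strategically closed poset of size $\alpha$ is tame.

We use the standard facts on iterations and lifting embeddings in [C], and the following results.

**(LS)** [LS] Forcing of size $<\nu$ does not change whether $\nu$ is measurable, strongly compact or supercompact. The measures on $\nu$ in the extension are exactly those generated by ground model measures.

**(H)** [H] Let $V[G]$ be an extension by $\mathbb A*\dot{\mathbb B}$, where $\mathbb A$ is nontrivial, $|\mathbb A|<\delta$, and $\dot{\mathbb B}$ is forced to be $(\delta+1)$-strategically closed. Let $\nu>\delta$. If $W$ is a measure on $\nu$ in $V[G]$, then $W\cap V\in V$. If $\nu$ is supercompact in $V[G]$, it is supercompact in $V$.

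**(L)** [L] A supercompact $\kappa$ has a *Laver function* $\ell:\kappa\to V_\kappa$. For every $x$ and every cardinal $\theta\ge\kappa+|\mathrm{trcl}(x)|$ there is a $\theta$-supercompactness embedding $i:V\to N$ with $i(\ell)(\kappa)=x$. Here $\mathrm{crit}(i)=\kappa$, $i(\kappa)>\theta$ and ${}^\theta N\subseteq N$.

**(D)** [S] If $\kappa$ is uncountable and $2^\kappa=\kappa^+$, then $\diamondsuit_{\kappa^+}$ holds.

Let $\kappa$ be inaccessible and $\mu<\kappa$ an infinite cardinal. An iteration $\mathbb P=\langle\mathbb P_\alpha,\dot{\mathbb Q}_\alpha:\alpha<\kappa\rangle$ is *spaced*, with *stage set* $S$, if the following hold.

- $S$ is an unbounded set of inaccessibles in $(\mu,\kappa)$. Write $\alpha^*=\min(S\setminus(\alpha+1))$.
- $\mathbb Q_0=\mathrm{Add}(\mu^{++},1)$, and all other iterands outside $S$ are trivial.
- For $\alpha\in S$, $\dot{\mathbb Q}_\alpha\in V_{\alpha^*}$ is forced to be tame, $\alpha$-strategically closed and $\mu^{++}$-directed closed.
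- The supports are either *Easton* (bounded in every inaccessible $\gamma\le\kappa$) or *nonstationary* (nonstationary in every inaccessible $\gamma\le\kappa$).

For a generic $G$, write $G_\alpha$ for its restriction to $\mathbb P_\alpha$ and $G(\alpha)$ for the generic at stage $\alpha$. Write $p^{>\alpha}$ for the part of $p$ above $\alpha$, and $\mathbb P^{>\alpha}$ for the tail forcing in $V[G_{\alpha+1}]$.

We have $|\mathbb P_{\alpha+1}|<\alpha^*$ and $|\mathbb P|\le\kappa^+$. A union of fewer than $\alpha^*$ supports above $\alpha$ is a support. So the usual factor lemma applies. Every $\mathbb P_{\alpha+1}$-name for a tail condition is forced equivalent to some $p^{>\alpha}$. The tail is $\alpha^*$-strategically closed, and it is $\alpha^*$-directed closed if its iterands are.

**Lemma 2.1 (fusion).** Let $\mathbb P$ be spaced with nonstationary supports. For $\alpha<\kappa$, let $\dot D_\alpha$ be a $\mathbb P_{\alpha+1}$-name for a dense open subset of $\mathbb P^{>\alpha}$. Then for densely many $q$ there is a club $C\subseteq\kappa$ such that
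$$q\restriction(\alpha+1)\Vdash q^{>\alpha}\in\dot D_\alpha\quad\text{for all }\alpha\in C.$$

*Proof.* Fix names for winning strategies in the iterands that play trivially as long as the opponent does. Given $p_0$, we build decreasing conditions $p_\xi$, clubs $C_\xi$ disjoint from $\mathrm{supp}(p_\xi)$, and a continuous increasing sequence of ordinals $\alpha_\xi\in\bigcap_{\eta<\xi}C_\eta$, starting with $\alpha_0\in C_0$. We maintain that $\alpha_\xi\notin\mathrm{supp}(p_\xi)$ and that later conditions agree with $p_\xi$ on $\alpha_\xi+1$.

Given $p_\xi$, strengthen it above $\alpha_\xi$ so that its tail is forced into $\dot D_{\alpha_\xi}$. At each coordinate above $\alpha_\xi$, regard this as a move of Player I and reply by the strategy. This gives $p_{\xi+1}$. Choose $\alpha_{\xi+1}>\alpha_\xi$ in $\bigcap_{\eta\le\xi+1}C_\eta$.

At a limit $\xi$, put $p_\xi\restriction\alpha_\xi=\bigcup_{\eta<\xi}p_\eta\restriction(\alpha_\eta+1)$. Its support misses the club $\{\alpha_\eta:\eta<\xi\}$. The coordinate $\alpha_\xi$ lies in no earlier support, and we leave it trivial. At $\gamma>\alpha_\xi$ use the strategy, which is possible since $\xi<\gamma$. The support above $\alpha_\xi$ is a union of at most $|\xi|$ supports, so $p_\xi$ is a condition.

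Finally take $q=\bigcup_{\xi<\kappa}p_\xi\restriction(\alpha_\xi+1)$ and $C=\{\alpha_\xi:\xi<\kappa\}$. ∎

**Lemma 2.2.** Let $\mathbb P$ be spaced with nonstationary supports, and let $G$ be generic.

1. Every subset of $V$ of size $\le\kappa$ in $V[G]$ is covered by a set of size $\le\kappa$ in $V$.
2. $2^\kappa=\kappa^+$ in $V[G]$. If $M\subseteq V$ is an inner model with $V_{\kappa+1}\subseteq M$, then $M[G]$ and $V[G]$ have the same $H(\kappa^+)$.
3. No measure on $\kappa$ in $V[G]$ contains $\{\alpha:\mathcal P(\alpha)^{V[G]}\ne\mathcal P(\alpha)^{V[G_\alpha]}\}$.

*Proof.* Let $f:\kappa\to V$ be in $V[G]$. Apply Lemma 2.1 to the sets of tail conditions deciding $\dot f\restriction\alpha$. We obtain in $V$ a club $C$ and a sequence of $\mathbb P_{\alpha+1}$-names $\dot f_\alpha$, for $\alpha\in C$, whose values are the $f\restriction\alpha$. This gives (1). If $f:\kappa\to2$, the names can be taken in $V_\kappa$, which gives (2).

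It also follows that each $x\subseteq\kappa$ in $V[G]$ satisfies $x\cap\alpha\in V[G_\alpha]$ on a club, namely at the limit points of the corresponding $C$. Suppose a measure $W$ violates (3). Choose $x_\alpha\subseteq\alpha$ outside $V[G_\alpha]$ for $W$-almost all $\alpha$. Then $x=[\alpha\mapsto x_\alpha]_W$ satisfies $x\cap\alpha=x_\alpha$ almost everywhere, a contradiction. ∎

**Lemma 2.3.** Let $\mathbb P$ be spaced, and let $\dot{\mathbb Q}$ name a tame $\kappa$-directed closed poset, possibly trivial. Then $\mathbb P*\dot{\mathbb Q}$ is tame and $\mu^{++}$-directed closed. It creates no measurable cardinals, and no supercompact cardinals above $\mu$. Every measure on $\kappa$ in the extension restricts to a measure belonging to $V$.

*Proof.* We show by induction that $\mathbb P_\delta$ is tame for $\delta\le\kappa$. Only limit points $\delta$ of $S$ need an argument. Every sequence of ordinals of length $\alpha<\delta$ lies in $V[G_{\alpha+1}]$, and $|\mathbb P_\delta|\le\delta^+$. So it remains to check that $\delta^+$ stays regular and $2^\delta=\delta^+$.

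If $\delta$ is singular, both follow from the observation about short sequences, since $2^\delta=\delta^{\mathrm{cf}\,\delta}$. If $\delta$ is inaccessible, use $|\mathbb P_\delta|=\delta$ for Easton supports and Lemma 2.2 for nonstationary supports.

Directed closure is checked coordinatewise, and it prevents new measures on cardinals $\le\mu$. The remaining claims follow from (H) with $\mathbb A=\mathbb Q_0$ and $\delta=\mu^{+++}$. ∎

Now let $\mathbb P$ be spaced with nonstationary supports, and let $j:V\to M$ be the ultrapower by a measure $U$ on $\kappa$. Then $j(\mathbb P)_\kappa=\mathbb P$. For $p\in\mathbb P$ we have $j(p)\restriction\kappa=p$ and $\kappa\notin\mathrm{supp}(j(p))$.

Let $\mathbb Q^U\in M[G]$ be the iterand of $j(\mathbb P)$ at $\kappa$. For a measure $W$ on $\kappa$ in $V[G]$ or in a further extension, put
$$\mathbb Q^W=[\alpha\mapsto\mathbb Q_\alpha]_W,\qquad G^W=[\alpha\mapsto G(\alpha)]_W.$$

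**Lemma 2.4.** Let $\bar V$ be $V[G]$ or a generic extension of it, and let $h\in\bar V$ be $\mathbb Q^U$-generic over $M[G]$.

1. In $\bar V$, $j$ lifts to $j_h:V[G]\to M[G*h*H]$. Every element of the target is $j_h(f)(\kappa)$ for some $f\in V[G]$. Put $U_h=\{X\in\mathcal P(\kappa)^{V[G]}:\kappa\in j_h(X)\}$. If $h\in V[G]$, then $U_h$ is a measure in $V[G]$, its ultrapower map is $j_h$, and $G^{U_h}=h$.
2. Suppose $\mathbb Q^U\subseteq H(\kappa^+)^{M[G]}$, and let $W\supseteq U$ be a measure in $\bar V$. Then $\mathbb Q^U\subseteq\mathbb Q^W$. If moreover $h\subseteq G^W$, then $U_h\subseteq W$.

*Proof.* (1) Let $H$ be generated by $\{j(p)^{>\kappa}:p\in G\}$. A dense open subset of the tail in $M[G*h]$ has a name $j(\langle\dot D_\alpha\rangle)(\kappa)$. Choose $q\in G$ and $C$ as in Lemma 2.1. Since $\kappa\in j(C)$ and $j(q)\restriction(\kappa+1)\in G*h$, the dense set contains $j(q)^{>\kappa}$. Thus $H$ is generic and $j[G]\subseteq G*h*H$, so $j$ lifts. Every name in $M$ has the form $j(f)(\kappa)$, which gives the other assertions.

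(2) Let $M'=\bigcup_\beta j_W(V_\beta)$, where the $V_\beta$ are computed in $V$. The map $k([f]_U)=[f]_W$ is elementary from $M$ to $M'$ and fixes all ordinals $\le\kappa$. For $p\in G$,
$$k(p)=[\alpha\mapsto p\restriction\alpha]_W\in G':=[\alpha\mapsto G_\alpha]_W.$$
So $k$ lifts to $M[G]\to M'[G']$. The lift fixes every subset of $\kappa$, and hence every member of $H(\kappa^+)^{M[G]}$.

Write $q\in\mathbb Q^U$ as $(j(r)(\kappa))^G$, where $r\in V$ and $r(\alpha)$ names a member of $\dot{\mathbb Q}_\alpha$. Then
$$q=k(q)=[\alpha\mapsto r(\alpha)^{G_\alpha}]_W\in\mathbb Q^W.\tag{2.1}$$

Suppose $h\subseteq G^W$ and $X=\dot X^G\in U_h$. By the definition of $H$, there are $p\in G$ and $r$ as above, with $q\in h$, such that
$$p^\frown j(r)(\kappa)^\frown j(p)^{>\kappa}\Vdash\kappa\in j(\dot X).$$
Hence for $U$-almost all $\alpha$,
$$(p\restriction\alpha)^\frown r(\alpha)^\frown p^{>\alpha}\Vdash\alpha\in\dot X.$$
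By (2.1) and $q\in G^W$, this last condition belongs to $G$ for $W$-almost all $\alpha$. So $X\in W$. ∎

## 3. Preserving compactness

For inaccessible $\alpha>\mu$, let $\mathbb N_\alpha$ consist of the functions $s:\beta\to2$, with $\beta<\alpha$, such that $s^{-1}(1)\cap\delta$ is nonstationary in $\delta$ for every inaccessible $\delta\in(\mu,\beta]$. It is ordered by end-extension.

Conditions can be padded with zeros. The union of a chain of size $<\alpha$ is a condition unless its length is an inaccessible above $\mu$ that no member attains. So $\mathbb N_\alpha$ is $\mu^{++}$-directed closed. It is $\alpha$-strategically closed: Player II takes the union of the play and appends a $0$, and these zeros form the required clubs. It has size $\alpha$, so it is tame.

The generic set is stationary. Indeed, given a name for a club, build an $\omega$-chain forcing the club to be unbounded in the length of its union, and append a $1$. The generic set reflects at no inaccessible in $(\mu,\alpha)$. Hence $\alpha$ is not measurable in the extension, or in any further extension with the same subsets of $\alpha$.

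In this section $\mathbb P$ is spaced, and each iterand at $\alpha\in S$ is either $\dot{\mathbb N}_\alpha$ or forced to be $\alpha$-directed closed. The padding in the next proof is a variant of a device in [AKP].

**Lemma 3.1.** Let $i:V\to N$ be a $\theta$-supercompactness embedding with critical point $\kappa$, where $\theta\ge\kappa^+$. There is $r\in i(\mathbb P)$, with support above $\kappa$, such that $p^\frown r\le i(p)$ for densely many $p\in\mathbb P$.

*Proof.* For Easton supports take $r$ trivial. Otherwise, let $D$ be the set of $p$ for which there is a club $C$ such that, at every $\mathbb N$-stage $\alpha\in\mathrm{supp}(p)$, the length of $p(\alpha)$ is forced to exceed $\sup(C\cap\alpha)$. The set $D$ is dense: take $C$ disjoint from the support and pad with zeros. Since $\kappa\in i(C)$, for $p\in D$ each $\mathbb N$-coordinate of $i(p)$ above $\kappa$ is trivial or has length greater than $\kappa$.

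We have $i\restriction\mathbb P\in N$. In $N$, the union of the at most $\kappa^+$ sets $\mathrm{supp}(i(p))\setminus\kappa$ is a support lying above $\kappa$. Define $r$ on it recursively, maintaining $(p^\frown r)\restriction\gamma\le i(p)\restriction\gamma$ for all $p\in D$.

At stage $\gamma$, the condition $r\restriction\gamma$ forces that $\{i(p)(\gamma):p\in D\cap\dot G_\kappa\}$ is directed and of size $\le\kappa^+$. At a directed closed stage this set has a lower bound. At an $\mathbb N$-stage, the length of its union is either attained, or is above $\kappa$ with cofinality $\le\kappa^+$, so the union is a condition. Let $r(\gamma)$ name a lower bound. ∎

**Lemma 3.2.** Let $\dot{\mathbb Q}$ name a tame $\kappa$-directed closed poset, possibly trivial. Suppose that for arbitrarily large $\theta$ there is a $\theta$-supercompactness embedding $i:V\to N$ such that $i(S)\cap(\kappa,\theta]=\emptyset$ and the iterand of $i(\mathbb P)$ at $\kappa$ is $\dot{\mathbb Q}$. Then $\mathbb P*\dot{\mathbb Q}$ forces that $\kappa$ is supercompact.

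*Proof.* This is Laver's argument. Let $G*K$ be generic and $\lambda\ge\kappa$. Take $\theta\ge\lambda^{++}$ larger than the transitive closure of the forcing. The model $N[G*K]$ is closed under $\theta$-sequences in $V[G*K]$.

Force over $V[G*K]$ with the tail of $i(\mathbb P)$ below the condition $r$ of Lemma 3.1, and lift $i$ to $V[G]$. The set $i[K]$ belongs to the target, is directed, and has size less than $i(\kappa)$. Force with $i(\mathbb Q)$ below a lower bound for it, and lift $i$ to $V[G*K]$.

The seed $i[\lambda]$ gives a normal fine ultrafilter on $P_\kappa(\lambda)$ over $V[G*K]$. The two extra forcings add no $\theta$-sequences, so this ultrafilter belongs to $V[G*K]$. ∎

**Corollary 3.3 (Laver preparation with GCH).** Let $\delta$ be supercompact and $\mu<\delta$. There is a tame $\mu^{++}$-directed closed poset $\mathbb L(\mu,\delta)$ of size $\delta$ after which $\delta$ is supercompact and remains so under all tame $\delta$-directed closed set forcing.

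*Proof.* Use the Easton spaced iteration whose stages are the inaccessible $\alpha\in(\mu,\delta)$ with $\ell[\alpha]\subseteq V_\alpha$, for a Laver function $\ell$. At such a stage, if $\ell(\alpha)=(x,\theta)$ and $x$ names a tame $\alpha$-directed closed poset, force with $x$. Otherwise force trivially.

Given $\dot{\mathbb Q}$, take $i$ with $i(\ell)(\delta)=(\dot{\mathbb Q},\theta)$. For large $\theta$, the model $N$ agrees that $\dot{\mathbb Q}$ is tame and directed closed. Apply Lemma 3.2. ∎

The next lemma is a form of Magidor's argument, presented in [AC].

**Lemma 3.4.** Let $\kappa=\nu_0<\dots<\nu_m$ be measurable, and suppose $\kappa$ is measurable in $V[G]$. Suppose that for arbitrarily large $\theta$ there is a $\theta$-supercompactness embedding $i:V\to N$ such that $i(S)\cap[\kappa,\theta]=\{\nu_0,\dots,\nu_m\}$ and the iterand of $i(\mathbb P)$ at each $\nu_l$ is $\mathrm{Add}(\nu_l,1)$ or $\mathbb N_{\nu_l}$. Then $\kappa$ is strongly compact in $V[G]$.

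*Proof.* Fix $\lambda\ge\kappa$. Let $\mathcal A$ be the power set of $P_\kappa(\lambda)$ in $V[G]$, and take $\theta>|\mathcal A|+\nu_m$.

Force over $V[G]$ with $i(\mathbb P)/G$ below the condition $r$ of Lemma 3.1, obtaining $h_0*\dots*h_m*H$. This adds no sequences of length $<\kappa$. The embedding $i$ lifts to $V[G]$, and the seed $i[\lambda]$ gives a fine $\kappa$-complete ultrafilter on the algebra $\mathcal A$. The model $N[G*h_0*\dots*h_m]$ is closed under $\theta$-sequences in $V[G*h_0*\dots*h_m]$, so $H$ adds no $\theta$-sequences. Hence this ultrafilter lies in $V[G*h_0*\dots*h_m]$.

We now remove the $h_l$ one at a time, starting with $l=m$. Let $V'=V[G*h_0*\dots*h_{l-1}]$, let $\nu=\nu_l$, and let $\mathbb Q$ be the iterand at $\nu$. Suppose $q\in\mathbb Q$ forces over $V'$ that $\dot{\mathcal W}$ is a fine $\kappa$-complete ultrafilter on $\mathcal A$. In $V'$ the cardinal $\nu$ is measurable, by hypothesis if $l=0$ and by (LS) otherwise. Let $e:V'\to M'$ be the ultrapower by a measure on $\nu$.

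In $V'$, the poset $e(\mathbb Q)$ is $\nu^+$-strategically closed, and at most $|e(\nu^+)|=\nu^+$ of its dense subsets lie in $M'$. So $V'$ contains an $M'$-generic filter $K\ni e(q)$. Then
$$\{X\in\mathcal A:e(X)\in e(\dot{\mathcal W})^K\}$$
is a fine ultrafilter on $\mathcal A$ belonging to $V'$. It is $\kappa$-complete because $\mathrm{crit}(e)\ge\kappa$.

After $m+1$ steps we have such an ultrafilter in $V[G]$. ∎

## 4. Isolating a measure

Fix a measurable $\kappa$ and an infinite cardinal $\mu<\kappa$. Call a poset *admissible* if

- it is tame, $\mu^{++}$-directed closed, and of size less than $\kappa^{+\omega}$;
- it creates no measurable cardinals, and no supercompact cardinals above $\mu$;
- it preserves each of "$\kappa$ is supercompact" and "$\kappa$ is a limit of supercompact cardinals", when true.

A finite iteration of admissible posets is admissible.

The following notation is defined afresh in each ground model. Let $\ell$ be a Laver function if $\kappa$ is supercompact, and constantly $\emptyset$ otherwise. Let $I$ be the set of inaccessible $\alpha\in(\mu,\kappa)$ with $\ell[\alpha]\subseteq V_\alpha$. If $\kappa$ is a limit of supercompact cardinals, require the same of each $\alpha\in I$. Partition $I$ into

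- $I_{\rm iso}$, the members that are not limit points of $I$;
- $I_{\rm m}$, the remaining members that are measurable;
- $I_{\rm n}$, the remaining members that are not measurable.

The set $I_{\rm m}\cup I_{\rm n}$ consists of the inaccessibles in a club, so it belongs to every measure on $\kappa$. Every measure of order 0 contains $I_{\rm n}$.

Suppose $\kappa$ is supercompact. For any $x$ and any large successor cardinal $\theta$, there is a $\theta$-supercompactness embedding with $i(\ell)(\kappa)=(x,\theta)$. Call such embeddings *suitable for $x$*. They satisfy
$$\kappa\in i(I_{\rm m}),\qquad i(I)\cap(\kappa,\theta]=\emptyset.\tag{4.1}$$

A *standard iteration* is a spaced iteration with stage set $I$ such that every iterand at $\alpha\in I$ is $\alpha$-directed closed, and the iterand at $\alpha\in I_{\rm iso}$ is as follows. If $\kappa$ is not a limit of supercompact cardinals, it is $\mathrm{Add}(\alpha,1)$. Otherwise it is $\mathrm{Add}(\alpha,1)*\dot{\mathbb L}(\alpha,\delta_\alpha)$, where $\delta_\alpha<\alpha^*$ is the least supercompact above $\alpha$.

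**Lemma 4.1.** Let $\mathbb P$ be standard, and let $\dot{\mathbb Q}$ name a tame $\kappa$-directed closed poset of size $\le\kappa^+$, possibly trivial. If $\kappa$ is supercompact, assume there is $x$ such that the iterand of $i(\mathbb P)$ at $\kappa$ is $\dot{\mathbb Q}$ whenever $i$ is suitable for $x$. Then $\mathbb P*\dot{\mathbb Q}$ is admissible.

*Proof.* Use Lemmas 2.3 and 3.2. If $\kappa$ is a limit of supercompact cardinals, the forcing after stage $\alpha\in I_{\rm iso}$ is tame and $\delta_\alpha$-directed closed. So each $\delta_\alpha$ remains supercompact. ∎

### Step 1: an evasive measure

A *slalom* is a sequence $\Phi=\langle\Phi_\xi:\xi<\kappa^+\rangle$ with $\Phi_\xi\subseteq\mathcal P(\xi)$ and $|\Phi_\xi|\le\kappa$. A set $u\subseteq\kappa^+$ *escapes* $\Phi$ if $u\cap\xi\notin\Phi_\xi$ for unboundedly many $\xi<\kappa^+$.

Call a measure $U$ *evasive* if there is an enumeration $\langle A_\xi:\xi<\kappa^+\rangle\in M_U$ of $\mathcal P(\kappa)$ such that $\{\xi:A_\xi\in U\}$ escapes every slalom in $M_U$.

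**Proposition 4.2.** Some admissible poset forces that $\kappa$ has an evasive measure of order 0.

*Proof.* We refine the construction of [KP]. Let $\mathbb P$ be the standard iteration with Easton supports that is trivial on $I_{\rm m}\cup I_{\rm n}$. It is admissible by Lemma 4.1. Let $c_\alpha$ be the Cohen set added at $\alpha\in I_{\rm iso}$.

Let $j:V\to M$ be the ultrapower by a measure of order 0, and write $j(\mathbb P)=\mathbb P*\dot{\mathbb T}$. Since $|\mathbb P|=\kappa$, the model $M[G]$ is closed under $\kappa$-sequences in $V[G]$. So in $V[G]$ the poset $\mathbb T$ is $\kappa^+$-closed, and only $|j(\kappa^+)|=\kappa^+$ of its dense subsets lie in $M[G]$.

Each $M[G]$-generic $H\subseteq\mathbb T$ in $V[G]$ gives a lift of $j$, and so a measure $U_H$ with ultrapower $M[G*H]$. This measure has order 0, since no measurables were created. By the closure of $\mathbb T$ in $M[G]$, the slaloms of $M[G*H]$ are those of $M[G]$. There are $\kappa^+$ of them as counted in $V[G]$.

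Fix an enumeration $\langle A_\xi:\xi<\kappa^+\rangle\in M[G]$ of $\mathcal P(\kappa)^{V[G]}$, and put $u_H=\{\xi:A_\xi\in U_H\}$.

*Claim.* Given $t\in\mathbb T$, a slalom $\Phi\in M[G]$ and $\zeta<\kappa^+$, there are $t'\le t$ and $\xi>\zeta$ such that $u_H\cap\xi\notin\Phi_\xi$ whenever $t'\in H$.

The support of $t$ is bounded in $j(\kappa)$. Choose $\gamma\in j(I_{\rm iso})$ above it and above $\kappa$. Write $\gamma=j(f)(\kappa)$ with $f:\kappa\to I_{\rm iso}$. For $\beta<\kappa$, choose $\eta_\beta$ with
$$A_{\eta_\beta}=\{\alpha<\kappa:\beta\in c_{f(\alpha)}\}.$$
Then $\eta_\beta\in u_H$ if and only if $\beta$ is in the Cohen set that $H$ adds at $\gamma$.

Take $\xi<\kappa^+$ above $\zeta$ and all the $\eta_\beta$. Since $|\Phi_\xi|\le\kappa$, some $x\subseteq\kappa$ differs from $\{\beta:\eta_\beta\in y\}$ for every $y\in\Phi_\xi$. Extend $t$ at $\gamma$ so that the Cohen set there meets $\kappa$ in exactly $x$. This proves the claim.

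Now build $H$ in $\kappa^+$ steps, meeting every dense set and applying the claim to every pair $(\Phi,\zeta)$. Then $U_H$ is evasive. ∎

### Step 2: a pinned measure

**Proposition 4.3.** If $\kappa$ has an evasive measure of order 0, then some admissible poset forces that $\kappa$ has a pinned measure of order 0.

*Proof.* Let $U$ be evasive of order 0, with ultrapower $j:V\to M$ and witnessing enumeration $\langle A_\xi\rangle$. Put $u=\{\xi:A_\xi\in U\}$. Every proper initial segment of $u$ is in $M$.

Fix a symbol $*$ that is not a set of ordinals. Let $\mathbb D_\alpha$ consist of the sequences $d$ of length $<\alpha^+$ with $d(\xi)\in\mathcal P(\xi)\cup\{*\}$, ordered by end-extension. It is $\alpha^+$-directed closed and of size $\alpha^+$, hence tame.

Let $\mathbb P$ be the standard iteration with nonstationary supports that uses $\mathbb D_\alpha$ on $I_{\rm n}$ and is trivial on $I_{\rm m}$. It is admissible by Lemma 4.1. By Lemma 2.2(2), $\mathbb Q^U$ is the poset $\mathbb D_\kappa$ of $V[G]$.

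*Claim 1.* The set $u$ escapes every slalom in $M[G]$.

Let $\dot\Phi\in M$ name a slalom, and fix $p\in\mathbb P$ and $\zeta<\kappa^+$. Working in $M$, use Lemma 2.2(1) to choose, for each $\xi<\kappa^+$, a condition $p_\xi\le p$ and a set $\Psi_\xi\subseteq\mathcal P(\xi)$ of size $\le\kappa$ such that $p_\xi\Vdash\dot\Phi_\xi\cap M\subseteq\Psi_\xi$.

Then $\Psi$ is a slalom in $M$, so $u\cap\xi\notin\Psi_\xi$ for some $\xi>\zeta$. As $u\cap\xi\in M$, the condition $p_\xi$ forces $u\cap\xi\notin\dot\Phi_\xi$. The claim follows from the genericity of $G$ over $V$.

Call $d\in\mathbb D_\kappa$ *safe* if $d(\xi)\ne u\cap\xi$ for all $\xi\in\mathrm{dom}(d)$.

*Claim 2.* If $d$ is safe and $D\in M[G]$ is dense in $\mathbb D_\kappa$, then $d$ has a safe extension in $D$.

Work first in $M[G]$. For each $\xi\ge\mathrm{dom}(d)$, pad $d$ with $*$ to length $\xi$, and extend the result to some $d_\xi\in D$. Put
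$$\Phi_\xi=\{d_\xi(\eta)\cap\xi:\ \xi\le\eta<\mathrm{dom}(d_\xi),\ d_\xi(\eta)\ne *\}.$$
For smaller $\xi$ put $\Phi_\xi=\emptyset$. This is a slalom in $M[G]$. By Claim 1 there is $\xi\ge\mathrm{dom}(d)$ with $u\cap\xi\notin\Phi_\xi$.

The condition $d_\xi$ is safe. Below $\xi$ it is $d$ followed by stars. For $\eta\ge\xi$, the equality $d_\xi(\eta)=u\cap\eta$ would put $u\cap\xi$ in $\Phi_\xi$. This proves Claim 2.

*The generic.* Work in $V[G]$. By (D), fix a $\diamondsuit_{\kappa^+}$-sequence $\langle z_\xi\rangle$. List the dense subsets of $\mathbb D_\kappa$ lying in $M[G]$ as $\langle D_\iota:\iota<\kappa^+\rangle$. This is possible since $(\kappa^{++})^M<j(\kappa)<\kappa^{++}$.

Build a continuous chain of safe conditions $d^\iota$, starting with the empty sequence. Given $d^\iota$ of length $\xi$, append $z_\xi$ if $z_\xi\ne u\cap\xi$, and append $*$ otherwise. Then use Claim 2 to extend to a safe $d^{\iota+1}\in D_\iota$. At limits take unions, which are safe conditions.

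The chain generates an $M[G]$-generic filter $h\in V[G]$. Let $g=\bigcup h$. For every $w\subseteq\kappa^+$ in $V[G]$,
$$w=u\iff g(\xi)\ne w\cap\xi\ \text{ for all }\xi<\kappa^+.\tag{4.2}$$
The forward direction is safety. Conversely, suppose $w\ne u$. The lengths of the $d^\iota$ form a club, so one of these lengths $\xi$ satisfies $z_\xi=w\cap\xi\ne u\cap\xi$. Then $g(\xi)=w\cap\xi$.

*The pinning family.* By Lemma 2.4(1), $U_h$ is a measure in $V[G]$ whose ultrapower includes $M[G*h]$. It has order 0, since it extends $U$ and no measurables were created. We define a family $\mathcal F$ inside $M[G*h]$.

For each $\xi$ with $g(\xi)\ne*$ (so $\xi>0$, by safety), choose a surjection $e_\xi:\kappa\to\xi$ and put
$$Y_\xi=\{\alpha<\kappa:\exists\beta<\alpha\ \neg(\alpha\in A_{e_\xi(\beta)}\leftrightarrow e_\xi(\beta)\in g(\xi))\}.$$
For each $\xi<\kappa^+$, choose $x_\xi\subseteq\kappa$ coding $g\restriction\xi$ in the usual absolute way, by Gödel pairing and transitive collapse. Put
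$$Z_\xi=\{\alpha<\kappa:x_\xi\cap\alpha\text{ codes a member of }G(\alpha)\}.$$
Let $\mathcal F$ consist of all the $Y_\xi$ and $Z_\xi$.

Let $W$ be any measure on $\kappa$ in $V[G]$, and put $w=\{\eta:A_\eta\in W\}$. By normality and Łoś's theorem,
$$Y_\xi\in W\iff w\cap\xi\ne g(\xi),\qquad Z_\xi\in W\iff g\restriction\xi\in G^W.$$
In particular $\mathcal F\subseteq U_h$.

Conversely, suppose $\mathcal F\subseteq W$. The first equivalence and (4.2) give $w=u$, so $U\subseteq W$. The second gives $h\subseteq G^W$. By Lemma 2.4(2), $W=U_h$. So $U_h$ is pinned. ∎

### Step 3: an isolated measure

Let $\alpha$ be inaccessible and $\mathcal F\subseteq\mathcal P(\alpha)$. Let $J(\mathcal F)$ consist of the $X\subseteq\alpha$ such that $X\cap\triangle_{\beta<\alpha}F_\beta$ is nonstationary for some sequence of sets $F_\beta\in\mathcal F\cup\{\alpha\}$. This is the normal ideal, possibly improper, generated by the nonstationary sets and the complements of members of $\mathcal F$. It is closed under diagonal unions and under unions of fewer than $\alpha$ sets.

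Let $\mathbb M_\alpha(\mathcal F)$ be the set of partial functions $m$ from $\alpha$ to $2$ such that
$$\mathrm{dom}(m)\in J(\mathcal F)\quad\text{and}\quad m^{-1}(1)\text{ is nonstationary},$$
ordered by reverse inclusion. It is $\alpha$-directed closed and has size $\alpha^+$.

**Lemma 4.4.** Let $K\subseteq\mathbb M_\alpha(\mathcal F)$ be generic, and let $\chi=\bigcup K$.

1. $\chi:\alpha\to2$, and $K$ is the set of conditions included in $\chi$. For each $F\in\mathcal F$, the set $\chi^{-1}(1)\setminus F$ is nonstationary.
2. Given dense open sets $\langle D_\beta:\beta<\alpha\rangle$, densely many $m$ satisfy $t\cup m\restriction(\beta,\alpha)\in D_\beta$ for all $\beta<\alpha$ and all $t:\beta+1\to2$.
3. $\mathbb M_\alpha(\mathcal F)$ is tame.

*Proof.* (1) Any condition can be extended by zeros so that its domain covers a given member of $J(\mathcal F)$. Applied to singletons, this shows that $\chi$ is total. Applied to $\alpha\setminus F$, it gives $m\in K$ with $\chi^{-1}(1)\setminus F\subseteq m^{-1}(1)$. A condition included in $\chi$ is compatible with every member of $K$, so it belongs to $K$.

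(2) Starting from any $m_0$, build a continuous $\subseteq$-increasing sequence $\langle m_\beta:\beta<\alpha\rangle$. At step $\beta$, run through the fewer than $\alpha$ functions $t:\beta+1\to2$. For each one, extend the current condition $m'$, only above $\beta$, so that $t\cup m'\restriction(\beta,\alpha)\in D_\beta$.

Let $m=\bigcup_\beta m_\beta$. Step $\beta$ adds points only above $\beta$, and both $J(\mathcal F)$ and the nonstationary ideal are closed under diagonal unions. So $m$ is a condition, and it is as required.

(3) By (2), every $f:\alpha\to\mathrm{Ord}$ in the extension has the form $f(\beta)=\varphi(\chi\restriction(\beta+1))$ for a ground model function $\varphi$ on $2^{<\alpha}$. So $\alpha^+$ is preserved and $2^\alpha=\alpha^+$. Closure and size handle all other cardinals. ∎

**Proposition 4.5.** If $\kappa$ has a pinned measure of order 0, then some admissible poset forces that $\kappa$ has an isolated measure of order 0.

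*Proof.* Let $U$ be of order 0 and pinned by $\mathcal F$, with ultrapower $j:V\to M$. Since $\mathcal F\in M$ and $I_{\rm n}\in U$, we can write $\mathcal F=[\alpha\mapsto\mathcal F_\alpha]_U$ with $\mathcal F_\alpha\subseteq\mathcal P(\alpha)$ for $\alpha\in I_{\rm n}$. For $\alpha\in I_{\rm m}$, put $\mathcal F_\alpha=x$ if $\ell(\alpha)=(x,\theta)$ with $x\subseteq\mathcal P(\alpha)$, and $\mathcal F_\alpha=\emptyset$ otherwise.

Let $\mathbb P$ be the standard iteration with nonstationary supports that uses $\mathbb M_\alpha(\mathcal F_\alpha)$, computed in $V[G_\alpha]$, at each $\alpha\in I_{\rm m}\cup I_{\rm n}$. Let $\chi_\alpha=\bigcup G(\alpha)$. Then force over $V[G]$ with $\mathbb M=\mathbb M_\kappa(\mathcal F)$, obtaining $K$ and $\chi=\bigcup K$. The whole forcing is admissible by Lemma 4.1, using embeddings suitable for $\mathcal F$.

*Lifting $j$.* The definition of $\mathbb M$ involves only $\mathcal F$ and $H(\kappa^+)$, so $\mathbb Q^U=\mathbb M$ by Lemma 2.2(2). Lemma 2.4 gives, in $V[G*K]$, an embedding
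$$j_K:V[G]\to M^*=M[G*K*H].$$
Since $\mathcal F\subseteq U$, we have $\kappa\notin j_K(X)$ for every $X\in J(\mathcal F)^{V[G]}$. Thus for $m\in K$, the function $j_K(m)$ is undefined at $\kappa$, and its restriction to $\kappa$ is $m\subseteq\chi$. As $\chi\in M^*$, the function
$$m^+=\chi\cup\{(\kappa,1)\}\cup j_K(m)\restriction(\kappa,j(\kappa))$$
is a condition of $j_K(\mathbb M)$ extending $j_K(m)$.

The conditions $m^+$, for $m\in K$, generate a filter $K^+$. It is $M^*$-generic. Indeed, any dense open set in $M^*$ is $j_K(\langle D_\beta\rangle)(\kappa)$ for a sequence of dense open sets in $V[G]$. If $m\in K$ is as in Lemma 4.4(2), then $m^+$ belongs to this set by elementarity.

So $j_K$ lifts, inside $V[G*K]$, to $j^+:V[G*K]\to M^*[K^+]$. Let $U^+$ be the derived measure. It contains
$$E=\{\alpha\in I_{\rm n}:\chi(\alpha)=1\text{ and }\chi\restriction\alpha=\chi_\alpha\}.$$
It has order 0, since the members of $I_{\rm n}$ remain non-measurable.

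*$E$ isolates $U^+$.* Let $W$ be a measure in $V[G*K]$ with $E\in W$. By Lemma 4.4(1), $\mathcal F\subseteq W$. By Lemma 2.3, $W\cap V$ is a measure belonging to $V$. Since $\mathcal F$ pins $U$, we get $W\cap V=U$.

As $E\in W$, we have $[\alpha\mapsto\chi_\alpha]_W=\chi$. By Lemma 4.4(1) and Łoś's theorem, $G^W=\{m\in\mathbb Q^W:m\subseteq\chi\}$. Lemma 2.4(2) gives $\mathbb M\subseteq\mathbb Q^W$. Hence $K\subseteq G^W$, and the same lemma gives $U_K\subseteq W$.

Finally let $X=\dot X^K\in U^+$, with $\dot X\in V[G]$. For some $m\in K$, the condition $m^+$ forces $\kappa\in j_K(\dot X)$. So the set
$$B=\{\alpha\in I_{\rm n}:\chi_\alpha\cup\{(\alpha,1)\}\cup m\restriction(\alpha,\kappa)\Vdash_{\mathbb M}\alpha\in\dot X\},$$
which lies in $V[G]$, belongs to $U_K$ and hence to $W$. For $\alpha\in B\cap E$, the displayed condition is included in $\chi$, so it belongs to $K$. Thus $B\cap E\subseteq X$, and $X\in W$. Therefore $W=U^+$. ∎

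## 5. Proof of Theorem B

By Propositions 4.2, 4.3 and 4.5, after admissible forcing we may assume that $\kappa$ has a measure $U$ of order 0 isolated by a set $E$. Define $\ell$ and $I$ in this model. Shrink $E$ so that $E\subseteq I_{\rm n}$, and so that $\min E>\tau$ if $\tau<\kappa$.

We force with one more spaced iteration $\mathbb P$ with nonstationary supports. The iterand at $\alpha\in E$ depends on $\tau$.

- If $\tau\le\kappa^+$, let $t(\alpha)$ be $\tau$, $\alpha$ or $\alpha^+$ according as $\tau<\kappa$, $\tau=\kappa$ or $\tau=\kappa^+$. The iterand consists of a top element above an antichain whose members are the ordinals below $t(\alpha)$. This is Kaplan's splitting iterand [K1].
- If $\tau=\kappa^{++}$, the iterand is $\mathrm{Add}(\alpha^+,1)$.

Let $R=(I_{\rm m}\cup I_{\rm n})\setminus E$. The other iterands depend on the part of the theorem.

- **(a)** $\mathbb P$ is standard. At $\alpha\in R$, force trivially if $\alpha$ is measurable in $V[G_\alpha]$, and with $\mathrm{Add}(\alpha,1)$ otherwise.
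- **(b)** $\mathbb P$ is standard, with $\mathrm{Add}(\alpha,1)$ at every $\alpha\in R$.
- **(c)** The stage set is $I$ together with all measurables in $(\mu,\kappa)$. Force with $\mathbb N_\alpha$ at these measurables, and with $\mathrm{Add}(\alpha,1)$ at all other $\alpha\in I\setminus E$.

Lemma 2.3 gives the general preservation properties in the theorem.

**Exactly $\tau$ measures contain $E$.** By Lemma 2.4(1), distinct $M_U[G]$-generic filters $h\subseteq\mathbb Q^U$ in $V[G]$ give distinct measures $U_h$ containing $E$.

Suppose $\tau\le\kappa^+$. There are exactly $\tau$ such filters, one for each atom. Let $W\ni E$ be a measure in $V[G]$. Then $W\cap V=U$, by Lemma 2.3 and isolation. The filter $G^W$ picks an ordinal below $[t]_W=\tau$, so it includes one of these filters $h$. By Lemma 2.4(2), $W=U_h$.

Suppose $\tau=\kappa^{++}$. Then $\mathbb Q^U=\mathrm{Add}(\kappa^+,1)^{V[G]}$, and only $\kappa^+$ of its dense subsets lie in $M_U[G]$. Build a binary tree of conditions of height $\kappa^+$, with incompatible immediate successors, meeting the $\xi$-th dense set at level $\xi+1$. Its branches give $\kappa^{++}$ distinct generics. By GCH there are at most $\kappa^{++}$ measures in all.

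In particular, $\kappa$ is measurable in $V[G]$. All measures containing $E$ have order 0, since no measurables were created.

**The other measures.** Let $W$ be a measure on $\kappa$ in $V[G]$ with $E\notin W$. Since $W\cap V$ is a measure of $V$, we have $R\in W$.

In (b) and (c), every stage $\alpha\in R$ adds a new subset of $\alpha$. This contradicts Lemma 2.2(3). So $\kappa$ has exactly $\tau$ measures.

In (a), Lemma 2.2(3) shows that $W$ concentrates on those $\alpha\in R$ where the iterand is trivial. Each such $\alpha$ is measurable in $V[G_\alpha]$. It remains measurable in $V[G]$, since no further subsets of $\alpha$ are added. So $W$ does not have order 0, and $\kappa$ has exactly $\tau$ measures of order 0.

**Cardinals below $\kappa$.** In (c), every measurable in $(\mu,\kappa)$ is destroyed by $\mathbb N_\alpha$, and none is created. So $\kappa$ is the least measurable above $\mu$.

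In (b), the iteration is standard. If $\kappa$ was a limit of supercompact cardinals, it remains so by the proof of Lemma 4.1.

**Compactness of $\kappa$.** Suppose $\kappa$ is supercompact in $V$, and let $i:V\to N$ be suitable for $\emptyset$ with $\theta$ large. By (4.1), $\kappa\in i(R)$.

In (a), $N[G]$ is closed under $\theta$-sequences in $V[G]$, so $\kappa$ is measurable in $N[G]$. The iterand of $i(\mathbb P)$ at $\kappa$ is therefore trivial. By Lemma 3.2, $\kappa$ remains supercompact.

In (b), the only stage of $i(\mathbb P)$ in $[\kappa,\theta]$ is $\kappa$, with iterand $\mathrm{Add}(\kappa,1)$. By Lemma 3.4, $\kappa$ is strongly compact.

In (c), since $\theta$ is a successor cardinal, $V$ and $N$ have the same measurables in $[\kappa,\theta]$. These are exactly the stages of $i(\mathbb P)$ in that interval, and each such $\nu$ has iterand $\mathbb N_\nu$. If there are only finitely many measurables above $\kappa$, Lemma 3.4 shows that $\kappa$ is strongly compact. ∎

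## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Put $\mu_0=\omega$, and $\mu_i=\kappa_{i-1}$ for $i>0$.

First force with $\mathbb L(\mu_i,\kappa_i)$ for $i=0,\dots,n-1$, in increasing order. Relative to $\kappa_i$, the earlier preparations are small, and the later ones are tame and $\kappa_i$-directed closed. So afterwards each $\kappa_i$ is supercompact and indestructible by tame $\kappa_i$-directed closed forcing. By (LS), the measurables above $\kappa_{n-1}$ are unchanged.

Now apply Theorem B(c) to $(\kappa_i,\mu_i,\tau_i)$ for $i=n-1,\dots,0$, in decreasing order. When we reach $i$, the applications so far form a tame $\kappa_i$-directed closed forcing. So GCH holds and $\kappa_i$ is still supercompact. By induction, the measurables above $\kappa_i$ are $\kappa_{i+1},\dots,\kappa_{n-1}$ and the finitely many above $\kappa_{n-1}$.

Theorem B(c) therefore makes $\kappa_i$ strongly compact and the least measurable above $\mu_i$, with exactly $\tau_i$ measures. The forcing has size less than $\kappa_i^{+\omega}$, so by (LS) it preserves everything already arranged above $\kappa_i$. The model obtained after step $0$ is as required. ∎

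*Proof of Corollary C.* (1) Force with $\mathbb L(\omega,\delta)$, and then apply Theorem B(b) with $\mu=\delta$.

(2) Apply Theorem B(b) with $\mu=\omega$. The cardinal $\kappa$ remains a measurable limit of supercompact cardinals. By Lemma 2.3, none of the four iterations creates a measurable or supercompact cardinal, so $\kappa$ is still the least such limit.

(3) Apply Theorem B(b). Now GCH holds, and $\kappa$ has exactly $\tau$ measures. It is strongly compact, either directly or because a measurable limit of strongly compact cardinals is strongly compact [Me1].

Force with the Magidor iteration of Prikry forcings at all measurables below $\kappa$. It preserves cardinals, keeps $\kappa$ strongly compact, and makes $\kappa$ the least measurable [Ma]. Kaplan [K2, Theorem 0.1], extending work of Ben-Neria, proved that if GCH holds and $\kappa$ is a measurable limit of measurables, then the measures on $\kappa$ after this iteration are in bijection with those of the ground model. If the measurables are bounded below $\kappa$, the same follows from (LS). So $\kappa$ still has exactly $\tau$ measures. ∎

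The argument does not give UA, or linearity of the whole Mitchell order, together with a supercompact cardinal: Theorem B(a) controls only the measures of order 0.
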